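\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Sim}{\textsc{Sim}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\arrow}[1]{\xrightarrow{#1}}
\newcommand{\bit}{\mathsf{bit}}
\newcommand{\inp}{\mathsf{in}}
\newcommand{\goal}{\mathsf{goal}}
\newcommand{\In}{\mathrm{In}}

\begin{document}

\title{Simulation on Finite Systems Requires Almost Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The time complexity of the simulation problem on finite graphs is determined up to a polylogarithmic factor.
It is shown, without any unproven hypothesis, that every deterministic random access machine needs $\Omega(n^2/\log^c n)$ steps on graphs with $n$ nodes and edges, for a constant $c$.
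Hence the classical quadratic algorithms are essentially optimal, and simulation is strictly harder than bisimulation.
In fact, simulation is complete for quasi-quadratic time under quasi-linear time reductions.
Superlinear lower bounds are also obtained for planar graphs and for graphs of path-width $n^\varepsilon$.
The almost quadratic bound extends to ready and nested simulation, arc consistency, and model checking of modal equation systems.
\end{abstract}

\section{Introduction}

Bisimulation and simulation are the two standard ways of comparing the branching behaviour of transition systems.
On finite systems the following bounds have been known for more than thirty years.
The size of a graph is its number of nodes plus its number of edges (see Section~\ref{sec-prel} for further definitions).

\begin{thm}[\cite{PT87,BP95,HHK95}] \label{thm-known}
On graphs of size $n$, bisimilarity can be decided in time $O(n \log n)$ and the simulation preorder can be decided in time $O(n^2)$.
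\end{thm}

Later simulation algorithms, e.g.~\cite{RT07}, are faster if the simulation quotient is small, but they remain quadratic in the worst case.
This matches the general experience that simulation is the harder of the two problems, which is discussed by Ku\v{c}era and Mayr \cite{KM02}.
On finite systems the usual complexity classes do not show the difference, since both problems are $\mathsf{P}$-complete \cite{BGS92,SJ05}.
Ganardi, G\"oller, and Lohrey \cite{GGL18} compared the two problems on restricted graph classes and proved that simulation is $\mathsf{P}$-complete even for bounded path-width.
Groote and Martens \cite{GM24} showed that simulation cannot be decided in time $O(n^{2-\varepsilon})$ if the strong exponential time hypothesis holds.
That hypothesis implies $\mathsf{P} \neq \mathsf{NP}$.
As far as we know, no unconditional result excluded even a linear time algorithm.

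In this paper we prove that the quadratic bound in Theorem~\ref{thm-known} is optimal up to a polylogarithmic factor.
The lower bound needs no hypothesis, and it applies to all deterministic algorithms on a word RAM, whatever their method.
Our results are the following, where $c$ is a constant; see also Table~\ref{table}.
\begin{enumerate}
\item Deciding simulation between graphs of sizes $n_1$ and $n_2$ requires $n_1n_2/\log^c(n_1+n_2)$ steps.
This holds already for two labels and bounded out-degree.
\item Every problem that is solvable in time $n^2 \log^{O(1)} n$ can be reduced to simulation in time $n \log^{O(1)} n$.
\item On graphs of size $n$, simulation requires $n^{3/2}/\log^c n$ steps if the graphs are planar, and $nk/\log^c n$ steps if they have path-width at most $k \le n$.
\item The bound $\Omega(n^2/\log^c n)$ also holds for simulation equivalence, ready simulation, every level of nested simulation, arc consistency, and model checking of modal equation systems.
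\end{enumerate}
By (1) and Theorem~\ref{thm-known}, simulation is provably harder than bisimulation on finite systems.
Our lower bounds do not cover randomised algorithms.
But by (2), a randomised $O(n^{2-\varepsilon})$ algorithm for simulation would yield a polynomial speed-up for \emph{every} problem in deterministic quadratic time.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{r|c|c|c|}
 & path-width $k$ & planar graphs & general graphs \\ \hline
bisimulation & \multicolumn{3}{c|}{$O(n\log n)$} \\ \hline
simulation, upper bound & \multicolumn{3}{c|}{$O(n^2)$} \\ \hline
simulation, lower bound & $\Omega(nk/\log^c n)$ & $\Omega(n^{3/2}/\log^c n)$ & $\Omega(n^2/\log^c n)$ \\ \hline
\end{tabular}
\caption{Deterministic time on graphs of size $n$. The last row is proved in this paper.}
\label{table}
\end{table}

Our starting point is the $\mathsf{P}$-hardness proof in \cite{GGL18}.
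There, one graph stores a tape position of a Turing machine and the other graph stores a point in time.
Two graphs of size $n$ have about $n^2$ pairs of nodes, but in this way they describe only about $n$ computation steps.
We show that they can describe almost $n^2$ steps, even of a random access machine.
For this we use \emph{cube programs}, which are Horn programs whose atoms sit on the vertices of a hypercube.
A computation of length $T$ is captured by a cube program of polylogarithmic size on a cube with $O(T\log T)$ vertices.
Each of the two graphs then stores half of the coordinates of a vertex.
The lower bound follows by diagonalisation: an instance of size $n$ is large enough to describe the run of a too fast algorithm on that same instance.

Two lines of earlier work are closely related.
Unconditional polynomial lower bounds for games were derived from the time hierarchy theorem by Adachi, Iwata, and Kasai \cite{AIK84}, using the correspondence between time and alternating space \cite{CKS81}.
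Berkholz \cite{Ber13} showed in this way that multi-tape Turing machines cannot solve the existential $k$-pebble game in time $O(n^{(k-3)/12})$ for $k \geq 15$.
These reductions lose a constant factor in the exponent, so they say nothing about simulation, which corresponds to two pebbles.
Secondly, Heath, Kolesnikov, and Ostrovsky \cite{HKO23} and Heath \cite{Hea23} discovered that circuits with cycles can simulate random access machines with polylogarithmic overhead.
Sections~\ref{sec-once} and~\ref{sec-routing} follow their plan: memory cells are read only once, and read requests pass through a routing network that is evaluated on demand.
We give a complete construction because we need the wiring to be that of the hypercube, with the same rules at every vertex.

\section{Preliminaries} \label{sec-prel}

Logarithms are to base two, and $[m] = \{0,\dots,m-1\}$.
For a number $x$ we write $x_i$ for its bit of weight $2^i$.
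Thus $x \oplus 2^i$ is $x$ with bit $i$ flipped.

\subsection{Graphs and grids}

A \emph{graph} $G$ is finite and directed and has labelled edges $u \arrow{a} u'$.
Its \emph{size} $|G|$ is the number of nodes plus the number of edges.
It is \emph{deterministic} if no node has two outgoing edges with the same label.
Planarity and path-width refer to the underlying simple undirected graph.

The \emph{grid} with side lengths $s_1,\dots,s_p$ is the undirected graph on $[s_1]\times\dots\times[s_p]$ in which two points are adjacent if they differ in exactly one coordinate, and there by one.
For a grid $Y$ we write $|Y|$ for its number of points.

\subsection{Random access machines}

We use the deterministic word RAM.
A \emph{program} is a finite list of instructions.
With word size $w$ it works on a constant number of registers and on memory cells with addresses from $[2^w]$.
Each register and each cell holds $w$ bits.
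In one step the program can load or store a cell whose address is in a register, set a register to a constant, jump conditionally, accept, reject, or apply an operation from the \emph{instruction set} to registers.

The instruction set may be any finite set of operations that a Turing machine can compute in time polynomial in $w$.
It is fixed throughout the paper, and the exponents $c$ and $e$ below depend only on it.
Additional operations make a lower bound only stronger.
We therefore assume that the usual arithmetic, shift and bitwise operations are available, and that every operation can be executed for a smaller word size, which is passed as an argument.
Then a program can run another program of smaller word size, in a separate part of its memory, with constant slowdown.

An \emph{algorithm} is a program together with a constant $d$; on inputs of size $n$ it is run with word size $d\lceil\log n\rceil$.
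A bit string $\xi = \xi_0\xi_1\cdots$ is given by storing $\xi_i$ in cell $i$, where we set $\xi_i=0$ for $i \ge |\xi|$.
Encodings by bit strings are assumed to be self-delimiting.
Graphs are given by edge lists or adjacency lists, with one name per word.
\emph{Quasi-linear} and \emph{quasi-quadratic} time mean $n\log^{O(1)}n$ and $n^2\log^{O(1)}n$, respectively.

\subsection{Simulation}

\begin{defi}
A binary relation $R$ on nodes is a \emph{simulation} if, whenever $(u,v)\in R$ and $u \arrow{a} u'$, there is an edge $v \arrow{a} v'$ with $(u',v')\in R$.
We write $u \sqsubseteq v$ if some simulation contains $(u,v)$.
\end{defi}

We study the following problem.

\medskip\noindent
\begin{tabular}{@{}ll}
\multicolumn{2}{@{}l}{\Sim}\\
\textbf{Given:} & Graphs $G$ and $H$, a node $u$ of $G$, and a node $v$ of $H$\\
\textbf{Question:} & Does $u \sqsubseteq v$ hold?
\end{tabular}
\medskip

The complement of $\sqsubseteq$ is the least model of a Horn formula.
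For every edge $u \arrow{a} u'$ of $G$ and every node $v$ of $H$ it has the clause ``if $u' \not\sqsubseteq v'$ for all $v \arrow{a} v'$, then $u \not\sqsubseteq v$''.
Least models can be computed in linear time \cite{DG84}, so \Sim{} can be solved in time $O(|G|\cdot|H|)$.

\section{Complexity of simulation} \label{sec-main}

In this section we prove our two main results.

\begin{thm} \label{thm-lower}
There is a constant $c$ such that the following holds for every algorithm $\A$ for \Sim.
If $n=n_1+n_2$ is sufficiently large and $n_1,n_2\ge\log^c n$, then there is an instance with $|G|=n_1$ and $|H|=n_2$ on which $\A$ makes more than
\[
\frac{n_1n_2}{\log^c n}
\]
steps.
This remains true if \Sim{} is restricted to instances with two labels, out-degree at most four, and deterministic $G$.
\end{thm}

\begin{thm} \label{thm-complete}
\Sim{} is complete for quasi-quadratic time with respect to many-one reductions in quasi-linear time.
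\end{thm}

\subsection{Cube programs}

\begin{defi}
A \emph{cube program} $\Pi$ of dimension $\ell\ge1$ consists of finitely many unary predicates and finitely many rules of the forms
\[
p(x) \leftarrow q(x)\wedge q'(x) \qquad\text{and}\qquad p(x)\leftarrow q(x\oplus 2^i) \quad (i \in [\ell]).
\]
The variable $x$ ranges over $[2^\ell]$.
Among the predicates are $\goal$, $\inp_b$ and $\bit_{i,b}$ for $i\in[\ell]$ and $b\in\{0,1\}$.
On input $\xi$, an atom is \emph{derivable} if it follows by the rules from the atoms $\bit_{i,x_i}(x)$ and $\inp_{\xi_x}(x)$, where $x\in[2^\ell]$ and $i\in[\ell]$.
The program \emph{accepts} $\xi$ if $\goal(0)$ is derivable.
\end{defi}

We write $|\Pi|$ for the length of a binary encoding of $\Pi$; in particular $|\Pi|\ge\ell$.
The rules may be recursive.
Hence the order in which atoms are derived can depend on the input, and this is what makes random access possible.

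\begin{prop} \label{prop-cube}
There is a constant $e\ge1$ such that for every RAM program $M$ there is a constant $\kappa$ with the following property.
Given $1 \le \ell\le w$, one can compute in time $O(w^e)$ a cube program $\Pi$ of dimension $\ell$ with $|\Pi|=O(w^e)$ such that, for $T=\lfloor 2^\ell/(\kappa w)\rfloor$ and all $\xi$ with $|\xi|\le T$,
\[
\Pi \text{ accepts } \xi \iff M \text{ with word size $w$ accepts $\xi$ within $T$ steps.}
\]
The constants hidden in the $O$-notation depend on $M$.
\end{prop}

Note that $\Pi$ does not depend on $\xi$ or on its length.
The proposition is the combination of Lemmas~\ref{lem-once} and~\ref{lem-routing} below.

\subsection{Read-once machines} \label{sec-once}

A RAM may use the same cell very often, whereas a vertex of the cube carries only a few atoms.
We first pass to a machine that spreads its accesses evenly.

A \emph{read-once machine} of dimension $\ell$ is given by a Boolean circuit
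\[
F\colon\{0,1\}^B\times\{0,1\}^B\times\{0,1\}\to\{0,1\}^B .
\]
The elements of $\{0,1\}^B$ are its \emph{states}.
One designated bit says whether a state is \emph{accepting}, and another says whether it is a \emph{request}.
Further $\ell$ designated bits form its \emph{address}.
The \emph{run} on input $\xi$ is the sequence $(s_t)_{t\in[2^\ell]}$ with
\[
s_0=0^B, \qquad s_{t+1}=F(s_t,r_t,\xi_t).
\]
Here the \emph{answer} $r_t$ is $s_a$ if $s_t$ is a request with address $a$, and $r_t=0^B$ if $s_t$ is not a request.
The run is \emph{legal} if every request $s_t$ has an address $a\le t$ and no two requests have the same address.
It is \emph{accepting} if it contains an accepting state.
Thus the only memory of the machine is its own past, and each past state may be looked up once.

\begin{lem} \label{lem-once}
For every RAM program $M$ there is a constant $\kappa$ such that from $1 \le \ell\le w$ one can compute a read-once machine of dimension $\ell$ with the following property.
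For $T=\lfloor2^\ell/(\kappa w)\rfloor$ and $|\xi|\le T$, the run on $\xi$ is legal, and it is accepting if and only if $M$ with word size $w$ accepts $\xi$ within $T$ steps.
The construction takes time polynomial in $w$, with an exponent that does not depend on $M$.
\end{lem}

\begin{proof}
Every state has a \emph{record} of $2w$ bits, which can hold two pointers or one word.
A \emph{pointer} $t>0$ refers to the record of $s_t$.
The memory of $M$ is represented by a binary tree of depth $w$.
The record of an inner node holds pointers to its two children, and the record of the $a$-th leaf holds the content of cell $a$.
The pointer $0$ stands for a subtree in which all cells are zero.
Besides the record and the designated bits, a state contains the current time, the registers and program counter of $M$, a pointer to the root (initially $0$), a buffer for $w+1$ records, and a constant number of counters.

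An access to cell $a$ has two phases.
In the first phase the machine requests the $w+1$ records on the path from the root to the $a$-th leaf, one after the other, and copies them to the buffer.
For the pointer $0$ it makes no request and uses the all-zero record.
It then performs the load or store on the buffered leaf.
In the second phase it writes the buffered records, from the leaf to the root, into the records of $w+1$ consecutive states.
In each inner record it replaces the pointer to the child on the path by the time at which that child has just been written.
Finally it updates the root pointer.
The second phase is carried out for loads as well as for stores.

Between accesses, the non-zero pointers of the current tree are pairwise distinct, refer to states that already exist, and have never been requested.
Indeed, an access requests only pointers on one path and replaces all of them by new ones.

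The whole run is as follows.
For $t<T$ the machine copies $\xi_t$ to the record of $s_{t+1}$.
Next, for each $i<T$, it requests $s_{i+1}$ and stores $\xi_i$ in cell $i$.
Then it executes up to $T$ steps of $M$ and enters an accepting state if $M$ accepts.
Afterwards it makes no more requests.
All non-zero pointers of the tree are larger than $T$, so the run is legal.
The work takes $O(Tw)$ steps, which fit into the run if $\kappa$ is large enough.

We have $B=O(w^2)$.
A Turing machine that is given $w$, $\ell$ and $T$ can compute the next state in time polynomial in $w$, with an exponent that depends only on the instruction set.
The standard translation of Turing machines into circuits yields $F$.
\end{proof}

\subsection{Routing requests on the cube} \label{sec-routing}

It is convenient to write cube programs in a more liberal notation.
An \emph{array} is a partial function from $[2^\ell]$ to bit strings of a fixed length.
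There is a total input array with $\In(x)=\xi_x$, which is never assigned to.
An \emph{assignment} has the form
\[
A(x) := \varphi\big(x,A_1(\theta_1),\dots,A_k(\theta_k)\big) \quad\text{if}\quad \psi\big(x,A_1(\theta_1),\dots,A_k(\theta_k)\big).
\]
Here $A,A_1,\dots,A_k$ are names of arrays, $\varphi$ and $\psi$ are Boolean circuits, and each $\theta_j$ is one of the terms $x$, $x\oplus2^i$, $x-1$.
The assignment is \emph{applicable} at $x$ if all entries $A_j(\theta_j)$ are defined and $\psi$ is true.
Entries at position $-1$ are never defined.

A \emph{solution} of a set of assignments is a family of arrays with the following two properties.
\begin{itemize}
\item It is \emph{closed}: if an assignment is applicable at $x$, then $A(x)$ is defined and has the assigned value.
\item It is \emph{reachable}: every defined entry can be produced from $\In$ by finitely many applications of assignments.
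\end{itemize}

\begin{lem} \label{lem-compile}
From a set of assignments one can compute in polynomial time a cube program with predicates $A_{j,b}$ such that the following holds for every input for which a solution exists.
The atom $A_{j,b}(x)$ is derivable if and only if, in the solution, $A(x)$ is defined and its $j$-th bit is $b$.
\end{lem}

\begin{proof}
With auxiliary predicates we can express longer conjunctions and flips of several bits.
We can also express $p(x)\leftarrow q(x-1)$, namely by the rules
\[
p(x)\leftarrow \bit_{i,1}(x)\wedge\bigwedge_{j<i}\bit_{j,0}(x)\wedge q\big(x\oplus(2^{i+1}-1)\big) \qquad (i\in[\ell]).
\]
Consider an assignment.
By the above, every input gate $g$ of $\varphi$ and $\psi$ has two predicates $g_0$ and $g_1$ that give its value at $x$.
We may assume that all other gates are binary NAND-gates.
We may also assume that every input gate has a path to the output of $\psi$, since we can add conjuncts $g\vee\neg g$.
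For a gate $g$ with inputs $g',g''$ and for all $b',b''\in\{0,1\}$ we add the rule
\[
g_{\mathrm{NAND}(b',b'')}(x)\leftarrow g'_{b'}(x)\wedge g''_{b''}(x).
\]
If $g$ is the $j$-th output of $\varphi$ and $o$ is the output of $\psi$, we add the rules $A_{j,b}(x)\leftarrow g_b(x)\wedge o_1(x)$.

These rules can imitate every application of an assignment.
By reachability, all atoms of the solution are therefore derivable.
For the converse we use induction on derivations.
Suppose that $A_{j,b}(x)$ is derived from $g_b(x)$ and $o_1(x)$.
The derivation of $o_1(x)$ contains an atom for every input gate.
By induction, all arguments of the assignment are defined in the solution, and all input atoms that were used agree with them.
Hence the assignment is applicable at $x$ and the $j$-th bit of its value is $b$.
The claim follows because the solution is closed.
\end{proof}

\begin{lem} \label{lem-routing}
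From a read-once machine of dimension $\ell$ one can compute in polynomial time a cube program $\Pi$ of dimension $\ell$ such that, for every input $\xi$ with a legal run, $\Pi$ accepts $\xi$ if and only if the run is accepting.
\end{lem}

\begin{proof}
The state $s_t$ will be stored at position $t$.
A request travels from there to the position given by its address, and the answer returns along the same route.

For $0\le h\le\ell$, an \emph{$h$-block} is an interval of length $2^h$ in $[2^\ell]$ that starts at a multiple of $2^h$.
For $h \geq 1$, an \emph{$(h,b)$-request} is a request whose address $a$ satisfies $a_{h-1}=b$.
A \emph{packet} is a pair of a state and a number, which is called its \emph{destination}.
We use arrays $Q_h$ of states, $N_{h,b}$ of numbers with $\ell+1$ bits, $P_{h,b,i}$ of packets, and $R_h$ and $\bar P_{h,b,i}$ of answers.

The run itself is computed by the following assignments.
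\begin{align}
Q_\ell(x) &:= 0^B &&\text{if } x=0 \label{a1}\\
Q_\ell(x) &:= F\big(Q_\ell(x-1),R_\ell(x-1),\In(x-1)\big) \label{a2}\\
R_\ell(x) &:= 0^B &&\text{if $Q_\ell(x)$ is no request} \label{a3}
\end{align}
The remaining assignments are present for all $1\le h\le\ell$, $b\in\{0,1\}$, $i\in[h]$, and both terms $y\in\{x,\,x\oplus2^i\}$.
Let $\chi_{h,b}(s)$ be $1$ if $s$ is an $(h,b)$-request and $0$ otherwise.
Requests are moved by
\begin{align}
N_{h,b}(x) &:= x+b\,2^{h-1} \quad\text{if } 2^h \mid x, \label{a4}\\
N_{h,b}(x) &:= N_{h,b}(x-1)+\chi_{h,b}(Q_h(x-1)) \quad\text{if } 2^h\nmid x, \label{a5}\\
P_{h,b,0}(x) &:= \big(Q_h(x),N_{h,b}(x)\big) \quad\text{if $Q_h(x)$ is an $(h,b)$-request}, \label{a6}\\
P_{h,b,i+1}(x) &:= P_{h,b,i}(y) \quad\text{if the destination $d$ of $P_{h,b,i}(y)$ has $d_i=x_i$}, \label{a7}\\
Q_{h-1}(x) &:= \text{the state in } P_{h,b,h}(x), \label{a8}
\end{align}
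and answers are moved by
\begin{align}
R_0(x) &:= Q_\ell(x), \label{a9}\\
\bar P_{h,b,h}(x) &:= R_{h-1}(x), \label{a10}\\
\bar P_{h,b,i}(x) &:= \bar P_{h,b,i+1}(y) \quad\text{if the destination $d$ of $P_{h,b,i}(x)$ has $d_i=y_i$}, \label{a11}\\
R_h(x) &:= \bar P_{h,b,0}(x). \label{a12}
\end{align}
These are $O(\ell^2)$ assignments with circuits of polynomial size.
Fix an input with a legal run $(s_t)$.
We describe a solution; entries that are not mentioned are undefined.

\medskip\noindent\emph{Queues and counters.}
Let $Q_\ell(t)=s_t$.
For $h<\ell$ and an $h$-block $I$, the array $Q_h$ contains the requests with address in $I$, in chronological order, at the first positions of $I$.
There is enough room because their addresses are distinct.
In particular, a request with address $a$ is stored at $Q_0(a)$.

Let $x$ lie in the $h$-block $I$.
The entry $N_{h,b}(x)$ is defined if $x=\min I$ or $Q_h(x-1)$ is defined, and then
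\[
N_{h,b}(x)=\min I+b\,2^{h-1}+\sum_{x'\in I,\ x'<x}\chi_{h,b}(Q_h(x')).
\]
The $(h,b)$-requests that $Q_h$ stores in $I$ are exactly the requests with an address in the lower ($b=0$) or upper ($b=1$) half of $I$.
Hence, if $Q_h(x)$ is an $(h,b)$-request, then $d=N_{h,b}(x)$ is the position of this request in $Q_{h-1}$.

\medskip\noindent\emph{Packets.}
For such $x$ and $d$, and for $0\le i\le h$, we set
\[
x^{(i)}=2^i\lfloor x/2^i\rfloor+(d \bmod 2^i) \qquad\text{and}\qquad P_{h,b,i}(x^{(i)})=(Q_h(x),d).
\]
Then $x^{(0)}=x$ and $x^{(h)}=d$, and $x^{(i+1)}$ results from $x^{(i)}$ by setting bit $i$ to $d_i$.
We have to check that no entry is defined twice.
This is the well-known argument for packing on the butterfly network \cite{Lei92}.
Suppose that $(h,b)$-requests at positions $x<x'$ with destinations $d$ and $d'$ satisfy $x^{(i)}=x'^{(i)}$.
Then $x$ and $x'$ lie in the same $i$-block, hence in the same $h$-block, and $2^i$ divides $d'-d$.
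But the formula for $N_{h,b}$ gives $0<d'-d\le x'-x<2^i$, which is a contradiction.

\medskip\noindent\emph{Answers.}
Let $R_0(x)=s_x$ for all $x$, and let $R_\ell(t)=0^B$ if $s_t$ is no request.
If $h \ge 1$ and $Q_h(x)$ is an $(h,b)$-request with address $a$, let $R_h(x)=s_a$ and $\bar P_{h,b,i}(x^{(i)})=s_a$ for $i\in[h]$.
Finally, let $\bar P_{h,b,h}=R_{h-1}$.
Then also $\bar P_{h,b,h}(x^{(h)})=s_a$; for $h=1$ this holds because $x^{(h)}=a$.

\medskip\noindent\emph{The family is closed.}
For \eqref{a1}--\eqref{a3} this is the definition of the run, since $R_\ell(t)=r_t$.
For \eqref{a4}--\eqref{a6}, \eqref{a9} and \eqref{a10} it is immediate from the definitions above.
An application of \eqref{a7} copies a packet from its position $x^{(i)}$ to its position $x^{(i+1)}$, and \eqref{a8} stores its request at $x^{(h)}=d$.
Assignment \eqref{a11} is applicable only at the position $x^{(i)}$ of a packet, and it copies the answer for this packet from $x^{(i+1)}$.
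Assignment \eqref{a12} is applicable only where $Q_h$ holds an $(h,b)$-request, and it copies the answer to this request.

\medskip\noindent\emph{The family is reachable.}
We proceed by induction on $t$, starting with \eqref{a1}.
Assume that we have produced $Q_\ell(t)$ and all entries of the arrays $Q_h$ that belong to times before $t$.
If $s_t$ is no request, then \eqref{a3} produces $R_\ell(t)$.
Otherwise, suppose that the entry $Q_h(x)$ belonging to time $t$ has been produced, where $h\ge1$.
All smaller positions in the $h$-block of $x$ belong to earlier times.
Hence \eqref{a4} and \eqref{a5} produce $N_{h,b}(x)$, and \eqref{a6}--\eqref{a8} move the request to $Q_{h-1}$.
In this way the request arrives at $Q_0(a)$, where $a$ is its address.
Since $a\le t$, the entry $Q_\ell(a)$ is available, and \eqref{a9}--\eqref{a12} carry it back to $R_\ell(t)$.
In both cases \eqref{a2} now produces $Q_\ell(t+1)$, unless $t=2^\ell-1$.
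After the last step, all remaining entries follow by \eqref{a4}, \eqref{a5}, \eqref{a9} and \eqref{a10}.

\medskip
We now apply Lemma~\ref{lem-compile}.
Let $p$ be the predicate which says that the accepting bit of $Q_\ell(x)$ is $1$.
Adding the rules $\goal(x)\leftarrow p(x)\wedge p(x)$ and $\goal(x)\leftarrow\goal(x\oplus2^i)$ for $i\in[\ell]$ yields $\Pi$.
\end{proof}

\subsection{From cube programs to simulation} \label{sec-graphs}

Next we distribute the bits of a position $x$ over two graphs.
In view of Section~\ref{sec-restricted} we allow several bits to be combined into one coordinate.

A \emph{layout} of dimension $\ell$ cuts the bit positions $0,\dots,\ell-1$ into non-empty intervals, called \emph{digits}.
From the least significant end, their lengths are $a_1,\dots,a_p$ (the \emph{lower} digits) and $b_1,\dots,b_q$ (the \emph{upper} digits).
Let $\mu$ be the maximal length of a digit.
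The layout defines the grid $Y$ with side lengths $2^{a_1},\dots,2^{a_p}$ and the grid $Z$ with side lengths $2^{b_1},\dots,2^{b_q},2^\mu$.
We identify a point $(y,z)\in Y\times Z$ with a pair $(x,r)$.
Here $x\in[2^\ell]$ is the number with the given digits, and $r\in[2^\mu]$ is the last coordinate of $z$, which serves as a counter.
For Theorems~\ref{thm-lower} and~\ref{thm-complete} all digits will have length one.

\begin{prop} \label{prop-graphs}
Let a cube program $\Pi$, a layout of the same dimension with grids $Y$ and $Z$, and an input $\xi$ with $|\xi|\le|Y|$ be given.
One can compute in time $O((|Y|+|Z|)\cdot|\Pi|^3)$ an instance $(G,H,u,v)$ with $|G|=O(|Y|\cdot|\Pi|^3)$ and $|H|=O(|Z|\cdot|\Pi|^3)$ such that
\[
u\not\sqsubseteq v \iff \Pi \text{ accepts } \xi .
\]
Moreover, either one of the following properties can be achieved.
\begin{enumerate}
\item[(a)] The path-widths of $G$ and $H$ exceed those of $Y$ and $Z$, respectively, by at most two.
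If $Y$ and $Z$ are planar, then so are $G$ and $H$.
\item[(b)] There are two labels, all out-degrees are at most four, and $G$ is deterministic.
\end{enumerate}
\end{prop}

\begin{proof}
We first rewrite $\Pi$ and $\xi$ as a set of $O(|\Pi|)$ \emph{local rules} over $Y\times Z$.
A local rule $\rho$ has the form
\[
p(y,z)\leftarrow y\in Y_\rho\ \wedge\ z\in Z_\rho\ \wedge\bigwedge_{j=1}^{k_\rho} q_{\rho,j}\big(f_{\rho,j}(y),g_{\rho,j}(z)\big).
\]
Here $0\le k_\rho\le2$, $Y_\rho\subseteq Y$, $Z_\rho\subseteq Z$, and the functions $f_{\rho,j}$ and $g_{\rho,j}$ map every point of their grid to itself or to a neighbour.
We call $p$ the \emph{head} of $\rho$.

The initial atoms for $\bit_{i,b}$ are given by one rule with $k_\rho=0$.
Since $|\xi|\le|Y|$, we have $\xi_x=1$ if and only if all upper digits of $x$ are zero and the lower digits point to a $1$ in $\xi$.
So the initial atoms for $\inp_1$ are given by one rule with $k_\rho=0$, and those for $\inp_0$ by two.
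The conjunction rules of $\Pi$ are kept, with the additional argument $r$.
For every predicate $p$ of $\Pi$ we add the rule $p(x,r)\leftarrow p(x,r-1)$.
Here and below, a move that would leave the grid has no effect.

Consider a rule $p(x)\leftarrow q(x\oplus2^i)$.
Let $\delta<2^\mu$ be the weight of bit $i$ within its digit.
Let $m_0(x)$ and $m_1(x)$ result from $x$ by increasing and decreasing this digit by one, respectively.
For $b\in\{0,1\}$ we take new predicates $t_b,t'_b$ and the rules
\begin{align*}
p(x,r)&\leftarrow x_i=b\wedge r=0\wedge t_b(x,r), &
t_b(x,r)&\leftarrow r<\delta\wedge t'_b(x,r+1),\\
t_b(x,r)&\leftarrow r=\delta\wedge q(x,r), &
t'_b(x,r)&\leftarrow t_b(m_b(x),r).
\end{align*}
The atom $t_b(x,0)$ can be derived from $q(m_b^\delta(x),\delta)$ and in no other way.
If $x_i=b$, then $m_b^\delta(x)=x\oplus2^i$.
By induction on derivations we obtain, for all predicates $p$ of $\Pi$ and all $r$, that $p(x,r)$ is derivable if and only if $p(x)$ is derivable in $\Pi$.
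Finally, we add the trivial rule $\rho_0$, which is $\goal(y,z)\leftarrow\goal(y,z)$.

Now we define the graphs.
The labels are the local rules $\rho$ and the pairs $(\rho,j)$ with $1\le j\le k_\rho$.
The graph $G$ has the nodes $y$ and $(y,\rho,j)$ for $y\in Y$, and the edges
\begin{align*}
&y\arrow{(\rho,j)}(y,\rho,j),\\
&(y,\rho,j)\arrow{\sigma}f_{\rho,j}(y) &&\text{if $\sigma$ has the head $q_{\rho,j}$ and $f_{\rho,j}(y)\in Y_\sigma$.}
\end{align*}
The outgoing edges of $(y,\rho,j)$ depend only on $q=q_{\rho,j}$ and $y'=f_{\rho,j}(y)$.
We write $\langle q,y'\rangle$ for any node of this kind.
The graph $H$ has the nodes $z$ and $(z,\rho,j)$ for $z\in Z$.
Each of them has its own copy of a node $\top$, which carries a loop for every label.
The other edges of $H$ are
\begin{align*}
&z\arrow{\rho}(z,\rho,j) \quad\text{if } z\in Z_\rho, && z\arrow{\rho}\top \quad\text{if } z\notin Z_\rho,\\
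&(z,\rho,j)\arrow{(\rho,j)}g_{\rho,j}(z), && (z,\rho,j)\arrow{\alpha}\top \quad\text{for all labels }\alpha\ne(\rho,j).
\end{align*}

\noindent\textbf{Claim.} $\langle q,y\rangle\not\sqsubseteq z$ if and only if $q(y,z)$ is derivable.

\medskip
We prove the direction from right to left by induction on the derivation.
Let $\sigma$ be its last rule, and assume that $\langle q,y\rangle\sqsubseteq z$.
Since $y\in Y_\sigma$, there is an edge $\langle q,y\rangle\arrow{\sigma}y$.
Since $z\in Z_\sigma$, we must have $y\sqsubseteq(z,\sigma,j)$ for some $j$, which is impossible if $k_\sigma=0$.
Following the label $(\sigma,j)$ we get $\langle q_{\sigma,j},f_{\sigma,j}(y)\rangle\sqsubseteq g_{\sigma,j}(z)$.
This contradicts the induction hypothesis for the $j$-th premise.

For the other direction consider the relation that consists of
\begin{itemize}
\item all pairs whose second component is a copy of $\top$,
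\item all pairs $(\langle q,y\rangle,z)$ such that $q(y,z)$ is not derivable, and
\item all pairs $(y,(z,\sigma,j))$ such that $q_{\sigma,j}(f_{\sigma,j}(y),g_{\sigma,j}(z))$ is not derivable.
\end{itemize}
We check that it is a simulation.
For pairs of the first kind there is nothing to show.
Take a pair of the second kind and an edge $\langle q,y\rangle\arrow{\sigma}y$.
If $z\notin Z_\sigma$, we answer with $\top$.
Otherwise some premise $j$ of $\sigma$ is not derivable at $(y,z)$, and we answer with $(z,\sigma,j)$.
From a pair of the third kind, the label $(\sigma,j)$ leads to a pair of the second kind, and every other label leads to a pair of the first kind.
This proves the claim.
We can therefore take $u=(0,\rho_0,1)$ and $v=0$, where $0$ denotes the origin of the respective grid.

The graphs have sizes $O(|Y|\cdot|\Pi|^2)$ and $O(|Z|\cdot|\Pi|^2)$.
They can be written down within the same time bounds, because a grid point fits into a word and every test and move takes constant time.

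The graphs satisfy (a).
No two grid points are adjacent in them.
Every triple is adjacent to a single grid point or to the two ends of a grid edge, and the copies of $\top$ are leaves or isolated.
Adding such nodes to a grid preserves planarity.
Given a path decomposition of the grid, we repeat a suitable bag once for every node and add this node and its copy of $\top$ to the repeated bag.

For (b) we encode the labels by distinct words over $\{a,b\}$ of a common length $O(\log|\Pi|)$.
For every node $s$ and every proper prefix $\pi$ of the code of one of its outgoing labels we take a node $(s,\pi)$, where $(s,\varepsilon)=s$.
For a letter $\gamma$ there is an edge $(s,\pi)\arrow{\gamma}(s,\pi\gamma)$ if the latter node exists.
There is an edge $(s,\pi)\arrow{\gamma}s'$ if $\pi\gamma$ is the code of $\alpha$ and $s\arrow{\alpha}s'$.
The pairs $((s,\pi),(t,\pi))$ with $s\sqsubseteq t$ form a simulation between the new graphs.
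Conversely, the code of $\alpha$ leads from an old node exactly to its $\alpha$-successors.
So every simulation between the new graphs restricts to a simulation between the old ones.
The old graph $G$ is deterministic, and the old graph $H$ has at most two successors per node and label.
Hence the new graphs satisfy (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-complete}]
We have seen that \Sim{} can be solved in quadratic time.
Let $L$ be decidable in time $O(n^2\log^a n)$, and let $M$ decide the complement of $L$ within this time.
Given $\xi$ of length $n$, we take the layout with $\ell'=\lceil\log n+(a+1)\log\log n\rceil$ lower digits and $\ell'$ upper digits, all of length one.
We may assume that the word size $w=O(\log n)$ of $M$ is at least $\ell=2\ell'$.
For large $n$, the number $T$ from Proposition~\ref{prop-cube} exceeds $n$ and the running time of $M$.
Propositions~\ref{prop-cube} and~\ref{prop-graphs} yield in quasi-linear time an instance with $u\sqsubseteq v$ if and only if $\xi\in L$.
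\end{proof}

\subsection{Lower bounds} \label{sec-diag}

Let $e$ be the constant from Proposition~\ref{prop-cube}.
For a number $n$ we use the abbreviations
\[
\lambda=\lceil\log n\rceil \qquad\text{and}\qquad \Lambda=\lambda^{3e+4},
\]
and we set $c=6e+11$.
Note that $\Lambda^2\lambda^2=o(\log^c n)$.

\begin{prop} \label{prop-diag}
Fix one of the variants (a) and (b) of Proposition~\ref{prop-graphs}, and let $\A$ be an algorithm.
Let $n=n_1+n_2$ be sufficiently large, and consider a layout of dimension $\ell$ whose grids satisfy
\[
\lambda^{e+1}\le|Y|\le n_1/\Lambda,\qquad |Z|\le n_2/\Lambda,\qquad 2^\ell\ge n\lambda^2 .
\]
Then there is an instance of \Sim{} with $|G|=n_1$, $|H|=n_2$ and the chosen property on which $\A$ gives the wrong answer or makes more than $2^\ell/\lambda^2$ steps.
\end{prop}

\begin{proof}
Let $D$ be the following RAM program.
It interprets its input $\xi$ as the encoding of two numbers $n_1,n_2$, a layout, and a cube program $\Pi$.
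It applies Proposition~\ref{prop-graphs} to $\Pi$, the layout, and \emph{the string $\xi$ itself}.
It adds isolated nodes until the graphs have sizes $n_1$ and $n_2$.
Then it runs $\A$ on the resulting instance and accepts if and only if $\A$ reports $u\sqsubseteq v$.

The program $D$ depends only on $\A$ and the chosen variant.
We run it with word size $w=d'\lambda$, where the constant $d'\ge2$ is large enough for the construction and for running $\A$.
Since $2^\ell\le|Y|\cdot|Z|\le n^2$, we have $\ell\le w$.
Let $\Pi$ be the cube program that Proposition~\ref{prop-cube} yields for $D$, $\ell$ and $w$.
The corresponding time bound is $T=\Omega(2^\ell/\lambda)$.
Let $\xi$ be the encoding of the given numbers $n_1,n_2$, the given layout (with digit lengths in unary), and this program $\Pi$.
The definition is not circular, because $\Pi$ does not depend on $\xi$.

Both $|\Pi|$ and $|\xi|$ are $O(\lambda^e)$.
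For large $n$ we therefore have $|\xi|\le|Y|$ and $|\xi|\le T$, and the graphs from Proposition~\ref{prop-graphs} have sizes at most $n_1$ and $n_2$.
So on input $\xi$ the program $D$ constructs in $O(n)$ steps an instance $(G,H,u,v)$ of the required form.

Assume that $\A$ answers correctly on this instance within $2^\ell/\lambda^2$ steps.
Then $D$ halts after $O(n+2^\ell/\lambda^2)=O(2^\ell/\lambda^2)$ steps, which is at most $T$ for large $n$.
We obtain the contradiction
\[
u\sqsubseteq v \iff D \text{ accepts $\xi$ within $T$ steps} \iff \Pi\text{ accepts }\xi \iff u\not\sqsubseteq v .
\]
All constants in this argument depend only on $\A$ and the variant, not on the layout.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
We use variant (b) and digits of length one.
We choose the numbers of lower and upper digits such that $|Y|$ and $|Z|$ are the largest powers of two with $|Y|\le n_1/\Lambda$ and $|Z|\le n_2/\Lambda$.
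The counter takes two values, so
\[
2^\ell=\frac{|Y|\cdot|Z|}{2}\ge\frac{n_1n_2}{8\Lambda^2}.
\]
Since $n_1,n_2\ge\log^c n$, we have $n_1n_2\ge\frac n2\log^c n$.
For large $n$ this gives $2^\ell\ge n\lambda^2$, and also $|Y|\ge\lambda^{e+1}$.
By Proposition~\ref{prop-diag}, $\A$ makes more than $n_1n_2/(8\Lambda^2\lambda^2)\ge n_1n_2/\log^c n$ steps on some instance of the required form.
\end{proof}

Together with Theorem~\ref{thm-known} we obtain:

\begin{cor}
For no $\varepsilon>0$ can the simulation problem be reduced to the bisimulation problem in deterministic time $O(n^{2-\varepsilon})$.
\end{cor}

\section{Simulation on restricted graph classes} \label{sec-restricted}

Long digits give grids of a simpler shape, at the price of a larger counter.
In this section the number of labels is not fixed; it is polylogarithmic in the size of the graphs.

\begin{thm}
The following holds for the constant $c$ from Section~\ref{sec-diag}.
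\begin{itemize}
\item Every algorithm for \Sim{} on planar graphs makes, for all sufficiently large $m$, more than $m^{3/2}/\log^c m$ steps on some pair of planar graphs of size $m$.
\item Every algorithm for \Sim{} makes, for all sufficiently large $m$ and all $k$ with $\log^c m\le k\le m$, more than $mk/\log^c m$ steps on some pair of graphs of size $m$ and path-width at most $k$.
It suffices that the algorithm is correct on such pairs.
\end{itemize}
\end{thm}

\begin{proof}
We apply Proposition~\ref{prop-diag} with variant (a) and $n_1=n_2=m$.

For the first statement let $\mu$ be maximal with $4^\mu\le m/\Lambda$.
We take two lower digits and one upper digit, all of length $\mu$.
Then $Y$ and $Z$ are two-dimensional grids with $4^\mu$ points, and hence planar.
Moreover, $2^\ell=8^\mu\ge(m/(4\Lambda))^{3/2}$.

For the second statement let $j$ be maximal with $2^j\le\min\{k/4,\,m/(2\Lambda)\}$, and let $\mu=\lfloor\log(m/\Lambda)\rfloor-j\ge1$.
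We take one lower digit of length $\mu$, together with $j$ lower and $j$ upper digits of length one.
Each of $Y$ and $Z$ consists of $2^\mu$ layers with $2^j$ points, and edges connect only equal or consecutive layers.
So their path-width is less than $2^{j+1}\le k/2$, and the path-width of $G$ and $H$ is at most $k$.
Moreover,
\[
2^\ell=2^{\mu+j}\cdot2^j\ge\frac{m}{2\Lambda}\cdot\frac{k}{4\Lambda}.
\]

In both cases the assumptions of Proposition~\ref{prop-diag} hold for large $m$, and $2^\ell/\lambda^2$ is at least the claimed bound.
\end{proof}

\section{Further applications}

Theorem~\ref{thm-lower} carries over to every problem to which \Sim{} with two labels $a,b$ can be reduced in linear time.
We give three examples.
In each of them the Horn formula method from Section~\ref{sec-prel} gives a quadratic upper bound.

\subsection{Relations between simulation and bisimulation}

The \emph{ready simulation preorder} is the largest simulation that relates only nodes with the same set of outgoing labels.
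The \emph{nested simulation preorders} are defined as follows: $\sqsubseteq_0$ is the universal relation, and $\sqsubseteq_{k+1}$ is the largest simulation that is contained in the inverse of $\sqsubseteq_k$.
Thus $\sqsubseteq_1$ is $\sqsubseteq$.
These preorders form a descending chain, and the induced equivalences are pairwise different already on finite trees \cite{GV92}.
On finite graphs their intersection is bisimilarity.
By the following result, every level of this chain is much harder than its limit.

\begin{cor}
The ready simulation preorder, the preorder $\sqsubseteq_k$ for every fixed $k\ge1$, and the equivalences induced by these preorders all require time $\Omega(n^2/\log^c n)$ on graphs of size $n$.
\end{cor}

\begin{proof}
Let $\preceq$ be one of the preorders.
Fix a finite graph with nodes $s,t$ such that $s\not\preceq t$.
In the case of $\sqsubseteq_k$ we choose them such that also $s\sqsubseteq_{k-1}t\sqsubseteq_{k-1}s$.
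Given an instance $(G,H,u,v)$, we form the disjoint union of $G$, $H$, the fixed graph, and a new node $\bot$.
We call the nodes of $G$ and $H$ \emph{old}, and we let $W$ consist of the old nodes and $\bot$.
We add an $a$-edge and a $b$-edge from every node in $W$ to $\bot$.
For a new label $\#$ we add a $\#$-edge from every old node to $s$ and from $\bot$ to $t$.
We claim that $u\preceq v$ holds in the new graph if and only if $u\sqsubseteq v$ held originally.

Since $s\not\preceq t$, no old node is below $\bot$.
Hence the restriction of $\preceq$ to old nodes is a simulation for the original edges.
Conversely, the original simulation preorder together with the identity is a simulation $R$ on the new graph.
All old nodes have the same outgoing labels, which settles the case of ready simulation.
For $\sqsubseteq_k$ we show $W\times W\subseteq{\sqsubseteq_j}$ for $j\le k-1$ by induction on $j$.
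For $j \geq 1$, the union of $W\times W$ and $\sqsubseteq_j$ is a simulation, because $\sqsubseteq_j$ relates $s$ and $t$ in both directions.
By induction this union is contained in the inverse of $\sqsubseteq_{j-1}$, and hence in $\sqsubseteq_j$.
It follows that $R$ is contained in the inverse of $\sqsubseteq_{k-1}$, and so in $\sqsubseteq_k$.

For the equivalences we add a node $x$ with $a$-edges to $u$ and $v$, and a node $x'$ with an $a$-edge to $v$.
If $x\preceq x'$, then $u\preceq v$.
If $u\preceq v$, then $x$ and $x'$ are equivalent.
This is immediate for ready simulation, and for $\sqsubseteq_k$ it follows by induction over the levels $j\le k$.
\end{proof}

\subsection{Arc consistency}

Arc consistency is the basic propagation method for constraint satisfaction.
Let an instance be given as a homomorphism problem from a graph $A$ to a graph $B$.
Then arc consistency \emph{can be established} if there is a relation $R$ that gives every node of $A$ a partner in $B$, is a simulation, and remains a simulation when all edges are reversed.
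Berkholz and Verbitsky \cite{BV18} proved lower bounds for algorithms that are based on constraint propagation.
The following bound holds for all deterministic algorithms.

\begin{cor}
Deciding whether arc consistency can be established for two graphs of size $n$ requires time $\Omega(n^2/\log^c n)$.
\end{cor}

\begin{proof}
Let $(G,H,u,v)$ be given, and let $\#$ and $\$$ be new labels.
The graph $A$ consists of $G$, a directed $\$$-cycle on new nodes $u_0,u_1,u_2$, and the edge $u_0\arrow{\#}u$.
The graph $B$ consists of $H$, a new node $\top$, and a directed $\$$-cycle on new nodes $v_0,v_1$.
It has $a$- and $b$-edges from $\top$, and $\#$-edges from $v_1$, to $\top$ and to all nodes of $H$.
It also has the edge $v_0\arrow{\#}v$.

Suppose that $u\sqsubseteq v$.
Let $R$ consist of the simulation preorder between $G$ and $H$, all pairs $(x,\top)$ with $x$ in $G$, and all pairs $(u_i,v_j)$.
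This is a simulation.
Incoming $a$- and $b$-edges are matched by edges from $\top$, the incoming $\#$-edge is matched by an edge from $v_1$, and $\$$-edges are matched on the cycle.

Conversely, let $R$ be as in the definition.
A partner of $u_0$ must be $v_0$ or $v_1$, and going once around the cycle of length three exchanges these two nodes.
Hence $(u_0,v_0)\in R$, and therefore $(u,v)\in R$.
No edge leaves $H$, so $u\sqsubseteq v$.
\end{proof}

\subsection{Model checking}

Cleaveland and Steffen \cite{CS93} showed that an alternation-free system of modal fixed point equations can be checked on a graph in time proportional to the product of the two sizes.
For a graph $G$ consider the equations
\[
X_u=\bigwedge_{u\arrow{a}u'}\langle a\rangle X_{u'}
\]
for all nodes $u$.
They have size $O(|G|)$, and in their greatest solution over $H$ the set $X_u$ consists of the nodes $v$ with $u\sqsubseteq v$.
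Hence the product of the sizes cannot be avoided:

\begin{cor}
Checking a system of modal greatest fixed point equations of size $n_1$ on a graph of size $n_2$ requires time $\Omega(n_1n_2/\log^c n)$, where $n=n_1+n_2$ and $n_1,n_2\ge\log^{c+1}n$.
\end{cor}

\section{Conclusion}

We have established the following:
\begin{enumerate}
\item The deterministic time complexity of simulation on graphs of size $n$ is $n^2$ up to a polylogarithmic factor.
In particular, simulation is strictly harder than bisimulation.
\item Simulation is complete for quasi-quadratic time.
\item Superlinear lower bounds persist for planar graphs and for path-width $n^\varepsilon$.
\item The almost quadratic bound carries over to ready and nested simulation, arc consistency, and model checking of modal equation systems.
\end{enumerate}

Several questions remain open.
Diagonalisation gives no lower bound for randomised algorithms, where only (2) and the conditional bound from \cite{GM24} are available.
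Our hard instances are sparse.
For graphs with $\nu$ nodes and $m$ edges the algorithm of \cite{HHK95} takes time $O(m\nu)$, and we do not know whether this is optimal for dense graphs.
Finally, our instances contain cycles, and our lower bound is trivial for bounded path-width.
It would be interesting to know whether simulation requires superlinear time on acyclic graphs, or on the graphs of bounded path-width for which it is $\mathsf{P}$-complete by \cite{GGL18}.

\begin{thebibliography}{HKO23}

\bibitem[AIK84]{AIK84}
A.~Adachi, S.~Iwata, and T.~Kasai.
Some combinatorial game problems require $\Omega(n^k)$ time.
\emph{Journal of the ACM}, 31(2):361--376, 1984.

\bibitem[Ber13]{Ber13}
C.~Berkholz.
Lower bounds for existential pebble games and $k$-consistency tests.
\emph{Logical Methods in Computer Science}, 9(4), 2013.

\bibitem[BGS92]{BGS92}
J.~L. Balc\'azar, J.~Gabarr\'o, and M.~S\'antha.
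Deciding bisimilarity is P-complete.
\emph{Formal Aspects of Computing}, 4:638--648, 1992.

\bibitem[BP95]{BP95}
B.~Bloom and R.~Paige.
Transformational design and implementation of a new efficient solution to the ready simulation problem.
\emph{Science of Computer Programming}, 24(3):189--220, 1995.

\bibitem[BV18]{BV18}
C.~Berkholz and O.~Verbitsky.
On the speed of constraint propagation and the time complexity of arc consistency testing.
\emph{Journal of Computer and System Sciences}, 91:104--114, 2018.

\bibitem[CKS81]{CKS81}
A.~K. Chandra, D.~C. Kozen, and L.~J. Stockmeyer.
Alternation.
\emph{Journal of the ACM}, 28(1):114--133, 1981.

\bibitem[CS93]{CS93}
R.~Cleaveland and B.~Steffen.
A linear-time model-checking algorithm for the alternation-free modal mu-calculus.
\emph{Formal Methods in System Design}, 2(2):121--147, 1993.

\bibitem[DG84]{DG84}
W.~F. Dowling and J.~H. Gallier.
Linear-time algorithms for testing the satisfiability of propositional Horn formulae.
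\emph{Journal of Logic Programming}, 1(3):267--284, 1984.

\bibitem[GGL18]{GGL18}
M.~Ganardi, S.~G\"oller, and M.~Lohrey.
The complexity of bisimulation and simulation on finite systems.
\emph{Logical Methods in Computer Science}, 14(4:5), 2018.

\bibitem[GM24]{GM24}
J.~F. Groote and J.~Martens.
A quadratic lower bound for simulation.
arXiv preprint, 2024.

\bibitem[GV92]{GV92}
J.~F. Groote and F.~Vaandrager.
Structured operational semantics and bisimulation as a congruence.
\emph{Information and Computation}, 100(2):202--260, 1992.

\bibitem[Hea23]{Hea23}
D.~Heath.
Parallel RAM from cyclic circuits.
arXiv preprint, 2023.

\bibitem[HHK95]{HHK95}
M.~R. Henzinger, T.~A. Henzinger, and P.~W. Kopke.
Computing simulations on finite and infinite graphs.
In \emph{Proceedings of FOCS 1995}, pages 453--462.

\bibitem[HKO23]{HKO23}
D.~Heath, V.~Kolesnikov, and R.~Ostrovsky.
Tri-state circuits: a circuit model that captures RAM.
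In \emph{Proceedings of CRYPTO 2023}.

\bibitem[KM02]{KM02}
A.~Ku\v{c}era and R.~Mayr.
Why is simulation harder than bisimulation?
In \emph{Proceedings of CONCUR 2002}.

\bibitem[Lei92]{Lei92}
F.~T. Leighton.
\emph{Introduction to Parallel Algorithms and Architectures: Arrays, Trees, Hypercubes}.
Morgan Kaufmann, 1992.

\bibitem[PT87]{PT87}
R.~Paige and R.~E. Tarjan.
Three partition refinement algorithms.
\emph{SIAM Journal on Computing}, 16(6):973--989, 1987.

\bibitem[RT07]{RT07}
F.~Ranzato and F.~Tapparo.
A new efficient simulation equivalence algorithm.
In \emph{Proceedings of LICS 2007}, pages 171--180.

\bibitem[SJ05]{SJ05}
Z.~Sawa and P.~Jan\v{c}ar.
Behavioural equivalences on finite-state systems are PTIME-hard.
\emph{Computing and Informatics}, 24(5):513--528, 2005.

\end{thebibliography}

\end{document}
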